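\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vN}{\operatorname{vN}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\CZ}{\C\langle Z\rangle}

\title[Absolute continuity and optimal H\"older regularity]{Absolute continuity and optimal H\"older regularity of non-commutative polynomials under finite free Fisher information}
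\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every self-adjoint polynomial of degree $d\geq1$ in variables of finite non-microstates free Fisher information has an absolutely continuous distribution. The density is locally in $L^3$ outside a finite set, and the cumulative distribution function is H\"older continuous with exponent $\frac{2}{3d}$. Both exponents are optimal.

We also prove that such a polynomial has finite free entropy whenever the variables have finite microstates free entropy, as conjectured by Charlesworth and Shlyakhtenko.
\end{abstract}

\maketitle

\section{Introduction}

Free entropy and free Fisher information were introduced by Voiculescu \cite{Voi93,Voi94,Voi98} as counterparts, for non-commuting random variables, of the basic quantities of information theory. There are two constructions. The microstates free entropy $\chi$ measures the volume of the matrix tuples that approximate given self-adjoint operators $X=(X_1,\dots,X_n)$. The non-microstates free Fisher information $\Phi^\ast$ rests on an integration by parts formula and leads to a second entropy $\chi^\ast$. One always has $\chi\leq\chi^\ast$ \cite{BCG}, and it is now known that the inequality can be strict even if both sides are finite \cite{OAI,Jek}.

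For a single variable, finiteness of these quantities has a concrete meaning: $\Phi^\ast$ is finite if and only if the distribution has a density in $L^3(\R)$, and $\chi$ is finite if and only if the distribution has finite logarithmic energy. A non-commuting tuple has no density, but one can ask how much regularity is passed on to the distribution of $P(X)$, for a self-adjoint polynomial $P$ of degree $d\geq1$.

Mai, Speicher, and Weber \cite{MSW14} proved that $P(X)$ is not a zero divisor if $\Phi^\ast(X)<\infty$, so that its distribution has no atoms. For free non-atomic variables this is due to Shlyakhtenko and Skoufranis \cite{SS}. The hypothesis was later weakened to full free entropy dimension \cite{CS,MSW17}, and the conclusion was extended to matrices of polynomials and to rational functions \cite{MSY}. To our knowledge, the strongest regularity result under $\Phi^\ast(X)<\infty$ is that of Banna and Mai \cite{BM}: the cumulative distribution function of $P(X)$ is H\"older continuous with exponent $\frac{2}{3(2^d-1)}$. This leaves room for a singular continuous part. Absolute continuity was known in special situations, for instance for semicircular variables, where the Cauchy transform is algebraic \cite{SS}. Assuming a dual system, which is more than $\Phi^\ast(X)<\infty$, Charlesworth and Shlyakhtenko \cite{CS} showed that the distribution is not purely singular, and that it is absolutely continuous if $P$ is homogeneous in each variable.

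The first part of this article gives the sharp quantitative form of the absence of zero divisors. If $\Phi^\ast(X)<\infty$, then
$$\|P(X)p\|\geq c\,\tau(p)^{3d/2}$$
for all projections $p$, with an explicit constant $c>0$ (Theorem \ref{main1}). This yields the optimal H\"older exponent $\frac{2}{3d}$. The scheme of lowering the degree comes from \cite{MSW14}, and it was used quantitatively in \cite{CS,BM}. We arrange it so that each step is linear in the error, which removes the exponential loss in $d$.

In the second part we prove that $\Phi^\ast(X)<\infty$ implies absolute continuity for every non-constant self-adjoint polynomial. The density is locally in $L^3$ outside a finite set which depends only on $P$ (Theorem \ref{main2} and Corollary \ref{cor-ac}). The method also excludes singular continuous spectrum for matrices of polynomials, and it applies to free variables with arbitrary absolutely continuous distributions (Theorem \ref{main-free}). As in \cite{CS}, a commutation relation shows that a certain gradient of $P$ degenerates on the singular spectrum. The new observation is that this gradient belongs to one polynomial function on a manifold of fixed finite dimension, so that Sard's theorem and the {\L}ojasiewicz inequality apply.

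The third part treats the entropy. Charlesworth and Shlyakhtenko conjectured in \cite[Section 3]{CS} that $\chi(X)>-\infty$ implies $\chi(P(X))>-\infty$. They verified this for polynomials close to a linear one and for free algebraic variables, and the conclusion was obtained in \cite{BM} under the hypothesis $\Phi^\ast(X)<\infty$. We prove the conjecture (Theorem \ref{main3}). The argument adapts the method of trajectories, developed for word maps by Larsen and Shalev \cite{LS} and by Avni, Glazer, and Larsen \cite{AGL}, to polynomials whose degree is proportional to the matrix size.

Two questions are not settled here. The global integrability exponent in Corollary \ref{cor-ac} exceeds $1$ by an amount of the correct order $1/d$, but we do not know its optimal value. We also do not know whether $\chi^\ast(X)>-\infty$ suffices in Theorem \ref{main3}; this variant is raised in \cite{CS} as well, and it is the one quoted in \cite{BM}.

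\section{Existence of conjugate variables and absence of approximate zero divisors}

We write $\CZ$ for the $\ast$-algebra of polynomials in non-commuting self-adjoint indeterminates $Z_1,\dots,Z_n$. Its monomials, including $1$, are called \emph{words}; thus $w^\ast$ is the word $w$ read backwards. The derivative $\partial_j:\CZ\to\CZ\otimes\CZ$ is the linear map given on words by
$$\partial_jw=\sum_{w=AZ_jB}A\otimes B.$$

Throughout, $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$, and $X=(X_1,\dots,X_n)$ is a tuple of self-adjoint elements of $M$. We assume, as we may, that $X$ generates $M$. The operator norm is denoted by $\|\cdot\|$ and the norm of $L^2(M,\tau)$ by $\|\cdot\|_2$.

\begin{definition}
Vectors $\xi_1,\dots,\xi_n\in L^2(M,\tau)$ form a \emph{conjugate system} for $X$ if
\begin{equation}\label{conjugate}
\tau(\xi_jP(X))=(\tau\otimes\tau)((\partial_jP)(X))
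\end{equation}
for all $P\in\CZ$ and all $j$. In this case $\Phi^\ast(X):=\sum_j\|\xi_j\|_2^2$; otherwise $\Phi^\ast(X):=\infty$.
\end{definition}

For the rest of this section let $\Phi^\ast(X)<\infty$, and put $\kappa:=2\Phi^\ast(X)^{1/2}$. Our analytic input is an estimate of Dabrowski.

\begin{lemma}[Lemma 12 in \cite{Dab}, in the form of Lemma 3.4 in \cite{MSW14}]\label{dabrowski}
For all $Q\in\CZ$ and all $j$,
$$\|(\tau\otimes\id)((\partial_jQ)(X))\|_2\leq2\|\xi_j\|_2\|Q(X)\|.$$
\end{lemma}

For $x\in M$ we define a linear map $\Delta_{x,j}:\CZ\to\CZ$ by
$$\Delta_{x,j}w:=\sum_{w=AZ_jB}\tau(xA(X))\,B.$$
For projections $x$ these are the reduction maps of \cite{MSW14}. They can be written as commutators.

\begin{lemma}\label{commutator}
There are linear maps $D_j:M\to L^2(M,\tau)$ such that $\|D_jx\|_2\leq\kappa\|x\|$ and
\begin{equation}\label{comm}
(\Delta_{x,j}P)(X)=D_j(xP(X))-D_j(x)P(X)
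\end{equation}
for all $x\in M$ and $P\in\CZ$.
\end{lemma}

\begin{proof}
For $x=Q(X)$ put $D_jx:=(\tau\otimes\id)((\partial_jQ)(X))$. By Lemma \ref{dabrowski} this is well defined and obeys the bound, and \eqref{comm} is the Leibniz rule. Applying \eqref{conjugate} to a product $QB$ gives
$$\tau\bigl(D_j(x)B(X)\bigr)=\tau\Bigl(x\bigl(B(X)\xi_j-(\id\otimes\tau)((\partial_jB)(X))\bigr)\Bigr).$$
Hence, if $(x_k)$ is a norm bounded sequence of polynomials in $X$ which converges in $\|\cdot\|_2$ to some $x\in M$, then $D_jx_k$ converges weakly in $L^2(M,\tau)$ to a limit depending only on $x$. Call it $D_jx$. Kaplansky's density theorem provides such a sequence with $\|x_k\|\leq\|x\|$, so the bound persists. Since $x_kP(X)$ approximates $xP(X)$ in the same sense, so does \eqref{comm}.
\end{proof}

The next proposition lowers the degree by one. We measure the error in operator norm, and we return to this norm after the step by discarding a small part of the projection.

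\begin{proposition}\label{reduction}
Let $P\in\CZ$ have degree $d\geq1$, and let $Z_jw$ be a word of length $d$ with coefficient $a\neq0$ in $P$. Let $p\in M$ be a non-zero projection and $0<\theta<1$. Then there are a polynomial $P'$ of degree $d-1$, in which $w$ has coefficient $a$, and a projection $p'\leq p$ such that
$$\tau(p')\geq(1-\theta)\tau(p)\qquad\text{and}\qquad\|P'(X)p'\|\leq\frac{2\kappa}{\theta^{1/2}\tau(p)^{3/2}}\,\|P(X)p\|.$$
\end{proposition}

\begin{proof}
Put $t:=\tau(p)$ and $\epsilon:=\|P(X)p\|$. As $M$ is finite, $P(X)=u|P(X)|$ with a unitary $u\in M$. The projection $q:=upu^\ast$ has trace $t$, and $\|qP(X)\|=\|p\,|P(X)|\|=\epsilon$.

Let $P':=t^{-1}\Delta_{q,j}P$. It contains no words longer than $d-1$, and those of length $d-1$ arise only by deleting the first letter of a word of length $d$. So $w$ has coefficient $a\tau(q)/t=a$. By \eqref{comm},
$$t\,P'(X)p=D_j(qP(X))\,p-D_j(q)\,P(X)p,$$
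whence $\eta:=\|P'(X)p\|_2\leq2\kappa\epsilon/t$. Let $p'$ be the spectral projection of $pP'(X)^\ast P'(X)p$, formed in $pMp$, for the interval $[0,\eta^2/(\theta t)]$. Then $\|P'(X)p'\|\leq\eta(\theta t)^{-1/2}$, and Markov's inequality gives $\tau(p-p')\leq\theta t$.
\end{proof}

Iteration gives our first main result.

\begin{theorem}\label{main1}
Assume $\Phi^\ast(X)<\infty$. Let $P\in\CZ$ have degree $d\geq1$, and let $a\neq0$ be the coefficient in $P$ of some word of length $d$.
\begin{itemize}
\item[(a)] For every projection $p\in M$,
$$\|P(X)p\|\geq|a|\left(\frac{\tau(p)^{3/2}}{16\sqrt{d\,\Phi^\ast(X)}}\right)^{d}.$$
\item[(b)] If $P=P^\ast$, then the distribution $\mu$ of $P(X)$ satisfies, for all $y\in\R$ and $\epsilon>0$,
$$\mu([y-\epsilon,y+\epsilon])\leq7\,\bigl(d\,\Phi^\ast(X)\bigr)^{1/3}\Bigl(\frac{\epsilon}{|a|}\Bigr)^{\frac{2}{3d}}.$$
\end{itemize}
\end{theorem}

\begin{proof}
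Let $t:=\tau(p)>0$, and apply Proposition \ref{reduction} $d$ times with $\theta=\frac1{2d}$. All projections that occur have trace at least $(1-\theta)^dt\geq t/2$. Each step therefore costs at most the factor
$$2\kappa\sqrt{2d}\,(t/2)^{-3/2}=16\sqrt{d\,\Phi^\ast(X)}\;t^{-3/2}.$$
The last polynomial is the constant $a$ and the last projection is non-zero, which proves (a). For (b), apply (a) to $P-y$ and the spectral projection of $P(X)$ for $[y-\epsilon,y+\epsilon]$, and note that $16^{2/3}<7$.
\end{proof}

The theorem of \cite{MSW14} on zero divisors follows from (a): if $P(X)x=0$, take for $p$ the range projection of $x$.

\begin{example}\label{sharp}
The exponents are optimal for all $n$ and $d$; for $d=1$ this was observed in \cite{BM}. Let $X_1$ have the density $(1-\gamma)x^{-\gamma}$ on $[0,1]$, where $0<\gamma<\frac13$, let $X_2,\dots,X_n$ be semicircular, and let all these variables be free. The densities are in $L^3$ and $\Phi^\ast$ is additive for free variables \cite{Voi98}, so $\Phi^\ast(X)<\infty$. The distribution of $X_1^d$ gives mass $\epsilon^{(1-\gamma)/d}$ to $[0,\epsilon]$, and $(1-\gamma)/d$ is arbitrarily close to $\frac2{3d}$.
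\end{example}

\begin{remark}
If $X$ has Lipschitz conjugate variables, then even $\|D_jx\|_2\leq\kappa'\|x\|_2$ for some $\kappa'$; see \cite[Section 2.4]{BM}. In the proof of Proposition \ref{reduction} we then get $\eta\leq2\kappa'\epsilon t^{-1/2}$, so $\tau(p)^{3/2}$ is replaced by $\tau(p)$. The H\"older exponent becomes $\frac1d$, in place of $\frac1{2^d-1}$ in \cite{BM}. The $d$-th power of a semicircular variable shows that this is optimal too.
\end{remark}

\section{Finite free Fisher information and absolute continuity}

No H\"older estimate with exponent below $1$ can exclude a singular continuous part, so a different argument is needed for that. It works equally well for matrices of polynomials, whose distributions we take with respect to $\frac1m\Tr\otimes\tau$. For a finite set $F\subset\R$ we put
$$\varphi_F(y):=\min\{1,\dist(y,F)\},$$
with $\varphi_\emptyset=1$.

\begin{theorem}\label{main2}
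For every self-adjoint $P\in M_m(\CZ)$ there is a finite set $F\subset\R$ with the following property. If $\Phi^\ast(X)<\infty$, then the restriction to $\R\setminus F$ of the distribution of $P(X)$ has a density $\rho$, and
$$\varphi_F\,\rho\in L^3(\R).$$
In particular, this distribution has no singular continuous part.
\end{theorem}

The exponent $3$ cannot be raised, even locally, since every compactly supported probability density in $L^3$ occurs for $P=Z_1$. For $m>1$ there may be atoms; they are described in \cite{MSY}. For $m=1$ we combine the theorem with the previous section.

\begin{corollary}\label{cor-ac}
Assume $\Phi^\ast(X)<\infty$, and let $P\in\CZ$ be self-adjoint of degree $d\geq1$. Then the distribution $\mu$ of $P(X)$ is absolutely continuous. More precisely,
$$\mu(E)\leq C|E|^{\frac4{9d+6}}$$
for some constant $C$ and all Borel sets $E\subset\R$, where $|E|$ is the Lebesgue measure. The density lies in $L^q(\R)$ for $1\leq q<1+\frac4{9d+2}$.
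\end{corollary}

\begin{proof}
By Theorem \ref{main1} there is no mass on $F$, so $\mu$ has the density $\rho$. Let $0<|E|\leq1$ and $0<\eta\leq1$. Theorem \ref{main1} on the $\eta$-neighbourhood of $F$ and H\"older's inequality on its complement give
$$\mu(E)\leq C\eta^{\frac2{3d}}+\eta^{-1}\|\varphi_F\rho\|_3\,|E|^{2/3}.$$
Take $\eta=|E|^{2d/(3d+2)}$. For $E=\{\rho>\lambda\}$ we have $\lambda|E|\leq\mu(E)$, so the resulting bound yields $|E|\leq C\lambda^{-(9d+6)/(9d+2)}$. This gives the last claim.
\end{proof}

Example \ref{sharp} shows that the density need not lie in $L^q$ for $q>1+\frac2{3d-2}$. We do not close the gap between the two thresholds.

\subsection{Tools for the proof of Theorem \ref{main2}}

Write $P=\sum_wP_w\otimes w$ with $P_w\in M_m(\C)$, and fix $d\geq1$ such that $P_w=0$ for words longer than $d$. Let $\mathcal I$ be the set of pairs $(a,A)$, where $1\leq a\leq m$ and $A$ is a word of length less than $d$. Define matrices $\Lambda_j$ indexed by $\mathcal I$ by
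$$(\Lambda_j)_{(b,B),(a,A)}:=(P_{A^\ast Z_jB})_{ab}.$$
They are Hermitian because $P_{w^\ast}=P_w^\ast$.

Let $T=(T_1,\dots,T_n)$ be bounded self-adjoint operators on a Hilbert space $\mathcal H$, and let $v=(v_1,\dots,v_m)\in\mathcal H^m$ be a unit vector. Inner products are linear in the first argument. To $(T,v)$ we associate
\begin{equation}\label{gram}
\Theta:\C^{\mathcal I}\to\mathcal H,\quad\Theta e_{(b,B)}:=B(T)v_b,\qquad\text{and}\qquad H:=\Theta^\ast\Theta.
\end{equation}
Hilbert--Schmidt norms $\|\cdot\|_{\HS}$ are not normalized.

\begin{lemma}\label{matrix}
For a Hermitian matrix $\Lambda$ and a positive semidefinite matrix $H$,
$$\|H^{1/2}\Lambda H^{1/2}\|_{\HS}^3\leq\|\Lambda\|_{\HS}\,\|H^{1/2}\Lambda H\|_{\HS}^2.$$
\end{lemma}

\begin{proof}
We may assume that $H$ is diagonal with entries $h_\alpha$. Since $|\Lambda_{\alpha\beta}|=|\Lambda_{\beta\alpha}|$,
$$\|H^{1/2}\Lambda H\|_{\HS}^2=\sum_{\alpha,\beta}h_\alpha h_\beta\frac{h_\alpha+h_\beta}2|\Lambda_{\alpha\beta}|^2\geq\sum_{\alpha,\beta}(h_\alpha h_\beta)^{3/2}|\Lambda_{\alpha\beta}|^2.$$
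Now apply H\"older's inequality, with weights $|\Lambda_{\alpha\beta}|^2$, to the sum $\sum h_\alpha h_\beta|\Lambda_{\alpha\beta}|^2=\|H^{1/2}\Lambda H^{1/2}\|_{\HS}^2$.
\end{proof}

We will use the {\L}ojasiewicz gradient inequality \cite[Proposition 6.8]{BiMi}: if $f$ is real analytic near a point $z_0$ of a real analytic Riemannian manifold, then there are $C>0$ and $0<\vartheta<1$ such that $|f-f(z_0)|^\vartheta\leq C\|\nabla f\|$ near $z_0$. It is the source of the set $F$.

\begin{proposition}\label{sard}
There is a finite set $F\subset\R$, depending only on $P$, such that for every $R>0$ there is a constant $C$ with
\begin{equation}\label{loj}
\varphi_F(y)\leq C\Bigl(\sum_{j=1}^n\|\Theta\Lambda_jH\|_{\HS}^{2/3}+\|(P(T)-y)v\|\Bigr)
\end{equation}
for all $y\in\R$ and all $\mathcal H,T,v$ as above with $\max_j\|T_j\|\leq R$.
\end{proposition}

\begin{proof}
Let $r$ be $m$ times the number of words of length at most $d$. We first reduce to $\mathcal H=\C^r$. Let $\mathcal K$ be the span of the vectors $B(T)v_b$, where $B$ has length at most $d$, and replace each $T_j$ by its compression to $\mathcal K$. By induction on the length of $B$, none of these vectors changes. Hence $\Theta$, $H$, and $P(T)v$ do not change either. Finally, extend the compressions by zero to a space of dimension $r$.

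Now consider the real polynomial
$$f(T,v):=\langle P(T)v,v\rangle$$
on the product of $M_r(\C)_{\mathrm{sa}}^n$ with the unit sphere of $(\C^r)^m$. Let $F$ be its set of critical values. This set is semialgebraic by the Tarski--Seidenberg theorem and has measure zero by Sard's theorem, so it is finite.

Near a regular point, $\|\nabla f\|$ is bounded below. Near a critical point $z_0$ we have $f(z_0)\in F$, so $\varphi_F(f)\leq|f-f(z_0)|^\vartheta\leq C\|\nabla f\|$. By compactness,
\begin{equation}\label{grad}
\varphi_F(f)\leq C\|\nabla f\|\qquad\text{whenever }\max_j\|T_j\|\leq R.
\end{equation}

The derivative of $f$ with respect to $T_j$, in a Hermitian direction $V$, is
$$\sum_{(a,A),(b,B)\in\mathcal I}(P_{A^\ast Z_jB})_{ab}\,\langle VB(T)v_b,A(T)v_a\rangle=\Tr(V\Theta\Lambda_j\Theta^\ast).$$
This component of the gradient thus has norm $\|H^{1/2}\Lambda_jH^{1/2}\|_{\HS}$. As $\|H^{1/2}\Lambda_jH\|_{\HS}=\|\Theta\Lambda_jH\|_{\HS}$, Lemma \ref{matrix} bounds it by $C\|\Theta\Lambda_jH\|_{\HS}^{2/3}$. The component along the sphere is $2(P(T)-f)v$. Both $\|(P(T)-f)v\|$ and $|f-y|$ are at most $\|(P(T)-y)v\|$. Since $\varphi_F$ is $1$-Lipschitz, \eqref{grad} implies \eqref{loj}.
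\end{proof}

\subsection{Proof of Theorem \ref{main2}}\label{proof2}

Put $Y:=P(X)\in M_m(M)$, and let $\mu$ be its distribution. Let $\mathcal H:=L^2(M,\tau)^m$, regarded as a space of rows, and let $T_j$ be left multiplication by $X_j$.

Fix $0<\epsilon\leq1$, and put $y_k:=k\epsilon$ and $I_k:=[y_k,y_k+\epsilon)$. Let $p_k$ be the spectral projection of $Y$ for $I_k$, and let
$$t_k:=(\Tr\otimes\tau)(p_k)=m\,\mu(I_k).$$
Only the finitely many $k$ with $t_k>0$ are considered. The $m$ rows $(p_k)_{b\bullet}$ of $p_k$, divided by $t_k^{1/2}$, form a unit vector $v^{(k)}\in\mathcal H^m$ with
\begin{equation}\label{approx}
\|(P(T)-y_k)v^{(k)}\|\leq\|(Y-y_k)p_k\|\leq\epsilon.
\end{equation}
Let $\Theta_k$ and $H_k$ be associated to $(T,v^{(k)})$ by \eqref{gram}. From $p_k^2=p_k=p_k^\ast$ we get
\begin{equation}\label{entries}
(H_k)_{(a,A),(c,W)}=t_k^{-1}\,\tau\bigl(W(X)(p_k)_{ca}A^\ast(X)\bigr).
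\end{equation}

\begin{proposition}\label{sum}
Assume $\Phi^\ast(X)<\infty$. There is a constant $C$, independent of $\epsilon$, such that for all $j$
$$\sum_kt_k^3\,\|\Theta_k\Lambda_jH_k\|_{\HS}^2\leq C\epsilon^2.$$
\end{proposition}

\begin{proof}
We apply $D_j$ to rows $x\in M^m$ entrywise. By \eqref{comm}, the $b$-th entry of $D_j(xY)-D_j(x)Y$ is
$$\sum_{a,A,B}(P_{A^\ast Z_jB})_{ab}\,\tau(x_aA^\ast(X))\,B(X).$$
This row does not change if a scalar is subtracted from $Y$. Fix $\gamma=(c,W)\in\mathcal I$, and put
$$x^{(k)}:=W(X)(p_k)_{c\bullet},\qquad z^{(k)}:=x^{(k)}(Y-y_k).$$
Take $x=x^{(k)}$ above, multiply by $p_k$ from the right, and use \eqref{entries}. The result is
\begin{equation}\label{identity}
t_k^{3/2}\,\Theta_k\Lambda_jH_ke_\gamma=D_j(z^{(k)})\,p_k-D_j(x^{(k)})\,(Y-y_k)p_k.
\end{equation}

For any signs $\sigma_k=\pm1$, orthogonality of the $p_k$ gives
$$\Bigl\|\sum_k\sigma_kp_k\Bigr\|\leq1\qquad\text{and}\qquad\Bigl\|\sum_k\sigma_kp_k(Y-y_k)\Bigr\|\leq\epsilon.$$
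So the entries of $\sum_k\sigma_kx^{(k)}$ have operator norm at most $\|W(X)\|$, and those of $\sum_k\sigma_kz^{(k)}$ at most $\epsilon\|W(X)\|$. Averaging over all choices of signs, we obtain
$$\sum_k\|D_jx^{(k)}\|_{\mathcal H}^2=\E\Bigl\|D_j\sum_k\sigma_kx^{(k)}\Bigr\|_{\mathcal H}^2\leq m\kappa^2\|W(X)\|^2,$$
and likewise $\sum_k\|D_jz^{(k)}\|_{\mathcal H}^2\leq m\kappa^2\|W(X)\|^2\epsilon^2$. Hence \eqref{identity} yields
$$\sum_kt_k^3\,\|\Theta_k\Lambda_jH_ke_\gamma\|^2\leq4m\kappa^2\|W(X)\|^2\epsilon^2.$$
It remains to sum over $\gamma$.
\end{proof}

We can now finish the proof of Theorem \ref{main2}. Apply \eqref{loj} to $v^{(k)}$ and $y_k$, take cubes, multiply by $t_k^3$, and sum over $k$. By \eqref{approx} and Proposition \ref{sum},
$$\sum_k\bigl(\varphi_F(y_k)\,\mu(I_k)\bigr)^3\leq C\epsilon^2.$$
This says that the step functions $g_\epsilon:=\epsilon^{-1}\sum_k\varphi_F(y_k)\mu(I_k)1_{I_k}$ are bounded in $L^3(\R)$. For every compactly supported continuous $\psi$ it follows that
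$$\Bigl|\int\psi\,\varphi_F\,d\mu\Bigr|=\lim_{\epsilon\to0}\Bigl|\int\psi\,g_\epsilon\,dy\Bigr|\leq C\|\psi\|_{3/2}.$$
So the measure $\varphi_F\,\mu$ has a density in $L^3(\R)$. As $\varphi_F$ vanishes only on $F$, the theorem is proved. \qed

\subsection{Freely independent variables}

For free variables, the assumption that their densities lie in $L^3$ can be dropped. The hypothesis that remains is clearly necessary for the last assertion below.

\begin{theorem}\label{main-free}
Let $X_1,\dots,X_n$ be free, with absolutely continuous distributions, and let $P\in M_m(\CZ)$ be self-adjoint. Then the distribution of $P(X)$ is absolutely continuous outside the finite set $F$ of Proposition \ref{sard}. If $m=1$ and $P$ is not constant, it is absolutely continuous.
\end{theorem}

\begin{proof}
We use a truncated form of the dual operators for free variables from \cite{Voi98}. Let $\rho_j$ be the density of $X_j$, fix $K>0$, and let $h_j$ be the indicator function of $\{\rho_j\leq K\}$. We identify $L^2(\vN(X_j))$ with $L^2(\rho_j\,dx)$. On this space the operator
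$$(S_jg)(x):=h_j(x)\;\mathrm{p.v.}\!\int\frac{g(y)h_j(y)\rho_j(y)}{y-x}\,dy$$
has norm at most $\pi K$, by the $L^2$-bound for the Hilbert transform. It satisfies $S_j(gX_j)-(S_jg)X_j=\tau(gh_j)h_j$.

By freeness, multiplication identifies $L^2(M,\tau)$ with $L^2(\vN(X_j))\otimes\mathcal H_j$. Here $\mathcal H_j$ is the closed span of $1$ and the alternating products of centered elements whose first factor is not from $\vN(X_j)$. Put $D_j:=S_j\otimes1$. Right multiplication by $X_i$ preserves $\mathcal H_j$ for $i\neq j$, and right multiplication by $X_j$ preserves $\mathcal H_j\ominus\C1$. Therefore $D_j(xX_i)-D_j(x)X_i=\delta_{ij}\tau(xh_j)h_j$. By induction, for every word $w$,
$$D_j(xw(X))-D_j(x)w(X)=\sum_{w=AZ_jB}\tau(xA(X)h_j)\,h_jB(X).$$

Keep the notation of Section \ref{proof2}. With the last formula in place of \eqref{comm}, the identity \eqref{identity} holds with $h_j\Theta_k$ and $\Theta_k^\ast h_j\Theta_k$ in place of $\Theta_k$ and $H_k$. The proof of Proposition \ref{sum} then gives
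$$\sum_kt_k^3G_{jk}^2\leq C_K\epsilon^2,\qquad\text{where }G_{jk}:=\|h_j\Theta_k\Lambda_j\Theta_k^\ast h_j\Theta_k\|_{\HS}.$$
Put $R_{jk}:=\|(1-h_j)\Theta_k\|_{\HS}$. The $\Theta_k$ are uniformly bounded, and $\sum_kp_k=1$. So, with $C$ independent of $K$ and $\epsilon$,
$$\|\Theta_k\Lambda_jH_k\|_{\HS}\leq G_{jk}+CR_{jk}$$
and
$$\sum_kt_kR_{jk}^2=\sum_{(b,B)\in\mathcal I}\|(1-h_j)B(X)\|_2^2\leq C\tau(1-h_j).$$

Let $E\subset\R\setminus F$ be a compact null set, and let $\mathcal J$ be the set of $k$ such that $I_k$ meets $E$. Then $\epsilon\cdot\#\mathcal J\to0$ as $\epsilon\to0$. For small $\epsilon$ and $k\in\mathcal J$, \eqref{loj} and \eqref{approx} give $\sum_j(G_{jk}^{2/3}+R_{jk}^{2/3})\geq c$, where $c>0$ is independent of $K$ and $\epsilon$. Multiply by $t_k$, sum over $\mathcal J$, and use H\"older's inequality:
$$c\,\mu(E)\leq C_K(\epsilon\cdot\#\mathcal J)^{2/3}+C\sum_j\tau(1-h_j)^{1/3}.$$
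Letting first $\epsilon\to0$ and then $K\to\infty$, we get $\mu(E)=0$. This proves the first assertion. The second follows because non-constant self-adjoint polynomials in free non-atomic variables have no atoms \cite{SS}.
\end{proof}

\section{Finite free entropy and logarithmic energy}

Finite free entropy does not imply absolute continuity, even for $n=1$, as the Cantor measure shows. It is, however, itself inherited by polynomials.

\begin{theorem}\label{main3}
If $\chi(X_1,\dots,X_n)>-\infty$, then $\chi(P(X))>-\infty$ for every non-constant self-adjoint $P\in\CZ$.
\end{theorem}

We recall the definition from \cite{Voi94}. Let $\Gamma_R(X;q,N,\gamma)$ be the set of $n$-tuples of Hermitian $N\times N$ matrices of norm at most $R$ whose normalized mixed moments up to order $q$ differ from those of $X$ by less than $\gamma$. Then $\chi(X)=\sup_R\chi_R(X)$, where
$$\chi_R(X)=\inf_{q,\gamma}\limsup_{N\to\infty}\Bigl(N^{-2}\log\operatorname{vol}\Gamma_R(X;q,N,\gamma)+\frac n2\log N\Bigr)$$
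and the volume is that of the Hilbert--Schmidt metric. For one variable with distribution $\mu$, the entropy equals $-\int U^\mu\,d\mu$ up to a universal additive constant \cite[Proposition 4.5]{Voi94}. Here
$$U^\nu(x):=\int\log\frac1{|x-y|}\,d\nu(y)$$
is the logarithmic potential of a measure $\nu$.

\subsection{Tools for the proof of Theorem \ref{main3}}

Let $G=(G_1,\dots,G_n)$ be independent GUE matrices of size $N$, each with density $(N/2\pi)^{N^2/2}\exp(-\frac N2\Tr G_j^2)$. By a \emph{Gaussian vector} we mean a centered, circularly symmetric Gaussian vector in $\C^N$ with covariance $N^{-1}\id$.

Order the words first by length and then lexicographically. Let $w_0$ be the largest word occurring in $P$, let $d\geq1$ be its length and $a$ its coefficient, and let $s$ be the number of words $w\leq w_0$, including $1$.

The first lemma reveals $G$ along the trajectories of a few vectors, as in \cite{LS,AGL}. For $P=Z_1$ this is the familiar tridiagonalization of a GUE matrix \cite{Tro}. What matters is that the number of revealed vectors grows only linearly with the degrees $K_l$.

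\begin{lemma}\label{trajectory}
Let $Q_1,\dots,Q_L$ be monic polynomials in one variable of degrees $K_1,\dots,K_L\geq1$. Put $r_l:=s(K_1+\dots+K_l)$, and assume $r_L<N$. If $v_1,\dots,v_L$ are Gaussian vectors, independent of each other and of $G$, then
$$\E\prod_{l=1}^L\|Q_l(P(G))v_l\|^{-2(N-r_l)}\leq\exp\Bigl(C_0N\sum_{l=1}^LK_l\Bigr),$$
where $C_0:=d+1+2\bigl|\log|a|\bigr|$.
\end{lemma}

\begin{proof}
Put $Y:=P(G)$. We form a list $b_1,b_2,\dots$ of vectors, made of $L$ consecutive blocks. The $l$-th block starts with $v_l$. It continues, for $i=0,\dots,K_l-1$ in turn, with the vectors $w(G)Y^iv_l$ for $1<w<w_0$ in increasing order, followed by $Y^{i+1}v_l$. This block has $1+(s-1)K_l$ entries, so its indices are at most $r_l$. Let $\mathcal U_k$ be the span of $b_1,\dots,b_k$, and put $\beta_k:=\dist(b_k,\mathcal U_{k-1})$.

Each entry other than the $v_l$ is given a letter $j(k)$ and a parent $\pi(k)<k$. If $b_k=w(G)Y^iv_l$ with $w=Z_jw'$, then $j(k):=j$, and the parent is the entry $w'(G)Y^iv_l$. The entry $Y^{i+1}v_l$ is treated in the same way, with $w=w_0$. In both cases
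$$b_k-a_kG_{j(k)}b_{\pi(k)}$$
is a deterministic linear combination of earlier entries, where $a_k:=1$ in the first case and $a_k:=a$ in the second. Since $Z_jw'<Z_jw''$ if and only if $w'<w''$, the map $\pi$ is strictly increasing on the indices with a given letter.

Let $\mathcal F_k$ be the $\sigma$-algebra generated by $b_1,\dots,b_k$. Each step reveals either some $v_l$, or the image under one $G_j$ of a vector that is already known. By unitary invariance and induction on $k$, the conditional law given $\mathcal F_{k-1}$ is therefore as follows. Each $G_j$ is known on the span $\mathcal V_j$ of the parents used so far for the letter $j$, and $G_j\mathcal V_j\subset\mathcal U_{k-1}$. The compressions of the $G_j$ to the spaces $\mathcal V_j^\perp$ are independent GUE matrices with entries of variance $1/N$, and the unused $v_l$ are Gaussian vectors independent of them.

Suppose that $b_1,\dots,b_{k-1}$ are linearly independent and that $b_k$ has the letter $j$. Let $u$ be the component of $b_{\pi(k)}$ orthogonal to $\mathcal V_j$. By monotonicity of $\pi$ we have $\mathcal V_j\subset\mathcal U_{\pi(k)-1}$, so $\|u\|\geq\beta_{\pi(k)}>0$. Modulo $\mathcal U_{k-1}$, the vector $b_k$ equals $a_kG_ju$. The space $\mathcal U_{k-1}^\perp$ has dimension $N-k+1$ and is orthogonal to both $\mathcal V_j$ and $u$. So the projection of $G_ju$ onto it is conditionally Gaussian with covariance $\|u\|^2N^{-1}\id$. Thus
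$$\beta_k=|a_k|\,\|u\|\,\gamma_k\geq|a_k|\,\beta_{\pi(k)}\gamma_k,$$
where $N\gamma_k^2$ is independent of $\mathcal F_{k-1}$ and has the Gamma distribution of shape $N-k+1$. If $b_k=v_l$, then $\gamma_k:=\beta_k$ has the same properties. By induction, all $\beta_k$ are almost surely positive, and the $\gamma_k$ are independent.

Since $Q_l$ is monic, $\|Q_l(Y)v_l\|$ is at least the value of $\beta_k$ at the last entry $Y^{K_l}v_l$ of the $l$-th block. Following the parents back to $v_l$, we find
$$\|Q_l(Y)v_l\|\geq|a|^{K_l}\prod_{k\in\mathcal C_l}\gamma_k$$
for a deterministic set $\mathcal C_l$ of $dK_l+1$ indices in that block. For $k\in\mathcal C_l$ we have $N_l:=N-r_l\leq N-k$, and hence
$$\E\,\gamma_k^{-2N_l}=N^{N_l}\frac{(N-k-N_l)!}{(N-k)!}\leq\frac{N^{N_l}}{N_l!}\leq e^N.$$
Multiplying these bounds proves the lemma.
\end{proof}

In the other direction, clustering of eigenvalues makes such negative moments large.

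\begin{lemma}\label{lower}
Let $Y$ be a Hermitian $N\times N$ matrix and $Q$ a polynomial with $\|Q(Y)\|\leq1$. Let $0<\sigma\leq1$, and suppose that $|Q|\leq\sigma$ at $N'\geq TN$ eigenvalues of $Y$, counted with multiplicity. Then, for a Gaussian vector $v$ and $0\leq r\leq TN/2$,
$$\E\,\|Q(Y)v\|^{-2(N-r)}\geq e^{-N}\sigma^{-TN}.$$
\end{lemma}

\begin{proof}
Let $z_i$ be the coordinates of $v$ in an eigenbasis of $Y$. The variables $N|z_i|^2$ are independent and standard exponential, so each is at most $x\in[0,1]$ with probability at least $x/e$. Require $N|z_i|^2\leq1$ for the $N'$ given eigenvalues and $N|z_i|^2\leq\sigma^2$ for the others. This event has probability at least $e^{-N}\sigma^{2(N-N')}$, and on it $\|Q(Y)v\|\leq\sigma$. The expectation is therefore at least $e^{-N}\sigma^{-2(N'-r)}$, and $2(N'-r)\geq TN$.
\end{proof}

The last tool is a criterion for finite energy. Its proof is a dyadic form of the truncation argument behind Maz'ya's capacitary inequalities \cite{Maz}. Put $J:=[-\frac14,\frac14]$.

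\begin{lemma}\label{energy}
Let $\mu$ be a probability measure on $J$. Suppose there is $B<\infty$ such that
\begin{equation}\label{criterion}
\sum_{i\in\mathcal J}4^{-i}u_i\leq B
\end{equation}
whenever $\mathcal J$ is a finite set of positive integers and, for each $i\in\mathcal J$, the number $u_i>0$ satisfies $\mu(\{U^{\nu_i}>u_i\})>2^{-i}$ for some probability measure $\nu_i$ on $J$. Then $\int U^\mu\,d\mu<\infty$.
\end{lemma}

\begin{proof}
Let $I_g(x)$ be the half-open dyadic interval of length $2^{-g}$ containing $x$. Fix $g_1\geq1$, and put $f(x):=\sum_{g=1}^{g_1}\mu(I_g(x))$ for $x\in J$. For $k\geq0$ let $E_k:=\{f>2^k\}$ and $m_k:=\mu(E_k)$. The sum $S:=\sum_{k\geq0}2^km_k$ is finite because $f$ is bounded, and $\int f\,d\mu\leq1+S$. We will bound $S$ independently of $g_1$.

Let $x\in E_{k+1}$, and let $g_0$ be the least index with $\sum_{g\leq g_0}\mu(I_g(x))>2^k$. This partial sum is constant on $I_{g_0}(x)$, so $I_{g_0}(x)\cap J\subset E_k$. A point $y\in J$ lies in at most $\log_2(1/|x-y|)$ of the intervals $I_g(x)$, $g\geq1$. Hence
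$$\int_{E_k}\log_2\frac1{|x-y|}\,d\mu(y)\geq\sum_{g=g_0}^{g_1}\mu(I_g(x))>2^k.$$
If $m_k>0$, the probability measure $\mu|_{E_k}/m_k$ thus has potential greater than $2^{k-1}/m_k$ on $E_{k+1}$.

Call $k$ good if $m_{k+1}>m_k/4$. Let $\mathcal J$ be the set of those $i\geq1$ for which some good $k$ satisfies $2^{-i}<m_{k+1}\leq2^{1-i}$, and let $k(i)$ be the largest such $k$. Then $m_{k(i)}<2^{3-i}$, so \eqref{criterion} applies with $u_i:=2^{k(i)+i-4}$. It gives $\sum_i2^{k(i)-i}\leq16B$, and therefore
$$\sum_{k\text{ good}}2^{k+1}m_{k+1}\leq\sum_{i\in\mathcal J}2^{k(i)+2}\,2^{1-i}\leq128B.$$
For the other $k$ we have $2^{k+1}m_{k+1}\leq\frac12\,2^km_k$. So $S\leq1+128B+S/2$, that is, $S\leq2+256B$.

Letting $g_1\to\infty$ shows that $\sum_I\mu(I)^2<\infty$, where $I$ runs over the dyadic intervals of length at most $\frac12$. Points at distance at most $2^{-g}$ lie in equal or adjacent dyadic intervals of length $2^{-g}$. Consequently
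\begin{align*}
\iint\log_2\frac1{|x-y|}\,d\mu(x)\,d\mu(y)&\leq1+\sum_{g\geq1}(\mu\otimes\mu)(\{|x-y|\leq2^{-g}\})\\
&\leq1+3\sum_I\mu(I)^2<\infty.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{main3}}

Choose $R\geq\max_j\|X_j\|$ with $\chi_R(X)>-\infty$. On $\Gamma_R(X;q,N,\gamma)$ the density of $G$ is at least $(N/2\pi)^{nN^2/2}e^{-nR^2N^2/2}$. So there is $c_0<\infty$ such that, for all $q$ and $\gamma$,
\begin{equation}\label{probability}
\limsup_{N\to\infty}N^{-2}\log\Prob\bigl(G\in\Gamma_R(X;q,N,\gamma)\bigr)\geq-c_0.
\end{equation}
Multiplying $P$ by a positive number changes $\chi(P(X))$ by a finite amount. We may therefore assume that $P$ has norm at most $\frac14$ on all tuples of operators of norm at most $R$. The distribution $\mu$ of $P(X)$ is then carried by $J$, and it suffices to verify \eqref{criterion}.

Let data as in Lemma \ref{energy} be given. List the numbers $2^{-i}$, $i\in\mathcal J$, as $T_1<\dots<T_L$, and relabel $\nu_i$ and $u_i$ accordingly. Then $T_1+\dots+T_l\leq2T_l\leq1$. For large $N$ put
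$$K_l:=\Bigl\lfloor\frac{T_lN}{4s}\Bigr\rfloor,\qquad\text{so that}\qquad r_l=s(K_1+\dots+K_l)\leq\frac{T_lN}2.$$

The truncated potentials $U_\eta^\nu(x):=-\int\log\max\{|x-y|,\eta\}\,d\nu(y)$ are continuous and increase to $U^\nu$ as $\eta\downarrow0$. Fix $\eta>0$ so small that each open set $O_l:=\{U_\eta^{\nu_l}>u_l+\eta\}$ satisfies $\mu(O_l)>T_l$. Choose monic polynomials $Q_l$ of degree $K_l$, with roots in $J$, whose empirical root measures converge weakly to $\nu_l$ as $N\to\infty$. The truncated potentials of these measures converge to $U_\eta^{\nu_l}$ uniformly on $J$, and they are bounded above by $-K_l^{-1}\log|Q_l|$. For large $N$ we thus have
$$|Q_l|\leq e^{-K_lu_l}\ \text{ on }O_l\cap J\qquad\text{and}\qquad|Q_l|\leq1\ \text{ on }J.$$

Since the $O_l$ are open, there are $q$ and $\gamma$, independent of $N$, with the following property: if $G\in\Gamma_R(X;q,N,\gamma)$, then for each $l$ at least $T_lN$ eigenvalues of $P(G)$ lie in $O_l$. For such $G$, the spectrum of $P(G)$ is contained in $J$, and Lemma \ref{lower} applies to each $Q_l$ with $\sigma=e^{-K_lu_l}$ and $r=r_l$. Conditioning on $G$ in Lemma \ref{trajectory}, we obtain
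$$\Prob\bigl(G\in\Gamma_R(X;q,N,\gamma)\bigr)\prod_{l=1}^Le^{-N}e^{K_lu_lT_lN}\leq\exp\Bigl(C_0N\sum_{l=1}^LK_l\Bigr).$$
Take logarithms, divide by $N^2$, and let $N\to\infty$. By \eqref{probability},
$$\sum_{l=1}^LT_l^2u_l\leq4sc_0+C_0.$$
The right-hand side does not depend on the chosen data, so \eqref{criterion} holds. Lemma \ref{energy} now shows that $\mu$ has finite logarithmic energy, which means that $\chi(P(X))>-\infty$. \qed

\begin{thebibliography}{MSW17}

\bibitem[AGL24]{AGL} N. Avni, I. Glazer, and M. Larsen, \emph{Fourier and small ball estimates for word maps on unitary groups}, arXiv:2402.11108.

\bibitem[BM20]{BM} M. Banna and T. Mai, \emph{H\"older continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information}, J. Funct. Anal. \textbf{279} (2020), 108710; arXiv:1809.11153.

\bibitem[BCG03]{BCG} P. Biane, M. Capitaine, and A. Guionnet, \emph{Large deviation bounds for matrix Brownian motion}, Invent. Math. \textbf{152} (2003), 433--459.

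\bibitem[BiM88]{BiMi} E. Bierstone and P. D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES \textbf{67} (1988), 5--42.

\bibitem[CS16]{CS} I. Charlesworth and D. Shlyakhtenko, \emph{Free entropy dimension and regularity of non-commutative polynomials}, J. Funct. Anal. \textbf{271} (2016), 2274--2292; arXiv:1408.0580.

\bibitem[Dab10]{Dab} Y. Dabrowski, \emph{A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption}, J. Funct. Anal. \textbf{258} (2010), 3662--3674.

\bibitem[Jek26]{Jek} D. Jekel, \emph{On counterexamples to the unification of free entropy}, arXiv:2610.27243.

\bibitem[LS12]{LS} M. Larsen and A. Shalev, \emph{Fibers of word maps and some applications}, J. Algebra \textbf{354} (2012), 36--48.

\bibitem[MSW14]{MSW14} T. Mai, R. Speicher, and M. Weber, \emph{Absence of algebraic relations and of zero divisors under the assumption of finite non-microstates free Fisher information}, arXiv:1407.5715.

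\bibitem[MSW17]{MSW17} T. Mai, R. Speicher, and M. Weber, \emph{Absence of algebraic relations and of zero divisors under the assumption of full non-microstates free entropy dimension}, Adv. Math. \textbf{304} (2017), 1080--1107.

\bibitem[MSY23]{MSY} T. Mai, R. Speicher, and S. Yin, \emph{The free field: realization via unbounded operators and Atiyah property}, J. Funct. Anal. \textbf{285} (2023), 110016.

\bibitem[Maz11]{Maz} V. Maz'ya, \emph{Sobolev spaces}, 2nd ed., Springer, 2011.

\bibitem[Ope26]{OAI} OpenAI, \emph{A finite-entropy separation of microstates and nonmicrostates free entropy}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[SS15]{SS} D. Shlyakhtenko and P. Skoufranis, \emph{Freely independent random variables with non-atomic distributions}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6267--6291.

\bibitem[Tro84]{Tro} H. F. Trotter, \emph{Eigenvalue distributions of large Hermitian matrices; Wigner's semi-circle law and a theorem of Kac, Murdock, and Szeg\H{o}}, Adv. Math. \textbf{54} (1984), 67--82.

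\bibitem[Voi93]{Voi93} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, I}, Comm. Math. Phys. \textbf{155} (1993), 71--92.

\bibitem[Voi94]{Voi94} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, II}, Invent. Math. \textbf{118} (1994), 411--440.

\bibitem[Voi98]{Voi98} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, V: Noncommutative Hilbert transforms}, Invent. Math. \textbf{132} (1998), 189--227.

\end{thebibliography}

\end{document}
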